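\documentclass[11pt]{amsart}

\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\En}{\mathcal E}
\newcommand{\Hm}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\defn}[1]{\textbf{#1}}

\title[Eigenvalues near the spectral gap]{Eigenvalues of random walk cluster \\ at the spectral gap with exponent $2/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a connected graph with $n$ vertices and bounded degree, McKenzie, Rasmussen and Srivastava bounded the number of random walk eigenvalues at or near the second one by $n/\log^{1/5-o(1)}n$. We determine the optimal exponent for eigenvalues near the second one. At most $Cn(\eta+\log^{-2}n)^{2/5}$ eigenvalues of the Laplacian lie between the spectral gap and $1+\eta$ times the gap, and $2/5$ cannot be increased, even for regular graphs. In particular, the second eigenvalue has multiplicity $O(n/\log^{4/5}n)$. We also answer their question about the support of closed walks.
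\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The \defn{spectral gap} of a finite connected graph is the smallest positive eigenvalue $\lambda_2$ of its Laplacian. The eigenvalue zero is simple, but $\lambda_2$ can be repeated, and many more eigenvalues can lie just above it. We ask how many when the degrees are bounded.

\citet{JTYZZ} met this problem in their work on equiangular lines. They showed that the second largest adjacency eigenvalue of a connected graph with $n$ vertices and bounded degree has multiplicity $O(n/\log\log n)$. Their argument also counts nearby eigenvalues, and \citet{HSZZ} used irregular graphs to show that the bound is optimal for this count.

For regular graphs, and for random walk in general, \citet*{MRS} proved the smaller bound $n/\log^{1/5-o(1)}n$, which again includes nearby eigenvalues. The optimal exponent remained open. Their proof shows that a random closed walk of length $2k$ visits at least a constant times $k^{1/5}$ vertices. They asked whether this power can be raised, which would improve their bound.

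In this paper, we find the optimal exponent for the number of eigenvalues near $\lambda_2$. We also show that the power $k^{1/5}$ cannot be raised. Our bound therefore needs a different argument, one step of which parallels the work of \citet{BP} on once-reinforced random walk.

\subsection{Main results}\label{ssec:main-results}

Fix $\Delta\geq2$. Let $G$ be a connected simple graph with vertex set $V$, with $n=|V|\geq2$, and with all degrees at most $\Delta$. Let $Lf(x)\coloneqq\sum_{y\sim x}(f(x)-f(y))$, let $m\colon V\to[1,\Delta]$ be any weight, and let
\[
0=\lambda_1<\lambda_2\leq\cdots\leq\lambda_n
\]
be the eigenvalues of $m^{-1}L$. For $m=\deg$, the numbers $1-\lambda_i$ are the eigenvalues of simple random walk. For $m=1$ we get the graph Laplacian. On a regular graph, either choice describes the adjacency spectrum. We write $N[a,b]$ for the number of indices $i$ with $a\leq\lambda_i\leq b$.

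\begin{theorem}[Eigenvalues near the gap]\label{thm:main}
There is a constant $C$, depending only on $\Delta$, such that for all $\eta,\delta\in[0,1]$,
\begin{align}
N[\lambda_2,(1+\eta)\lambda_2]&\leq Cn\bigl(\eta+\log^{-2}n\bigr)^{2/5}\, ,\label{eq:relative}\\
N[\lambda_2,\lambda_2+\delta]&\leq Cn\bigl(\delta^{2/9}+\log^{-4/5}n\bigr)\, .\label{eq:absolute}
\end{align}
In particular, $\lambda_2$ has multiplicity at most $Cn/\log^{4/5}n$.
\end{theorem}

For fixed $\eta$ or $\delta$ and large $n$, both bounds are attained up to a constant factor.

\begin{theorem}[Matching examples]\label{thm:sharp}
There is an absolute constant $c>0$ with the following property, for both $m=1$ and $m=\deg$. For every $\eta\in(0,1]$ there are arbitrarily large connected $4$-regular graphs with
\[
N[\lambda_2,(1+\eta)\lambda_2]\geq cn\eta^{2/5}\, .
\]
For every $\delta\in(0,1]$ there are arbitrarily large connected $4$-regular graphs with
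\[
N[\lambda_2,\lambda_2+\delta]\geq cn\delta^{2/9}\, .
\]
\end{theorem}

These theorems do not determine the largest \emph{exact} multiplicity of $\lambda_2$. Our bound $Cn/\log^{4/5}n$ improves the best one that we know, but it is far above the known examples; see Problem~\ref{prob:exact}.

The construction behind Theorem~\ref{thm:sharp} also answers the question about closed walks.

\begin{theorem}[Support of closed walks]\label{thm:closed}
There is an absolute constant $C$ with the following property. For every $k\geq1$ there are a connected $4$-regular graph with more than $2k$ vertices and a vertex $x$ such that a uniformly random closed walk of length $2k$ from $x$ visits at most $Ck^{1/5}$ distinct vertices in expectation.
\end{theorem}

\subsection{Proof overview}\label{ssec:proof-overview}

To see where the exponents come from, imagine $n/s$ traps, each a path of length $s$ hanging from the rest of the graph. The lowest normalized mode of a trap has eigenvalue of order $s^{-2}$ and sends out a current of order $s^{-3/2}$. Each trap has about $s$ vertices to itself, so this current spreads over at most about $s$ edges before it meets the current of another trap. The mode has size $s^{-5/2}$ on such an edge, and two adjacent traps interact with strength $s^{-5}$. A trap has about $s$ neighbors, and their interactions add in $\ell^2$. This predicts that the $n/s$ eigenvalues fill a window of width $s^{-9/2}$, or of relative width $s^{-5/2}$.

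The proof of Theorem~\ref{thm:main} makes no assumption about traps. Suppose that about $n/s$ eigenvalues lie in $[\lambda_2,(1+\eta)\lambda_2]$, and put $\theta=\eta+\log^{-2}n$. We show that $\theta\geq C^{-1}s^{-5/2}$.

\medskip
\noindent\textbf{Step 1. Add vertices one at a time.}
For $\mu$ slightly below $\lambda_2$, the matrix $L-\mu m$ is positive definite on every small set. For a small set $A$ and vertices outside it, this matrix defines a capacity $c_A(x)$ and a coupling $w_A(x,y)$. Adding $y$ to $A$ lowers the capacity of $x$ by exactly $w_A(x,y)^2/c_A(y)$. These decreases telescope, and Cauchy--Schwarz gives
\begin{equation}\label{eq:overview}
\Bigl(\sum_{y\in Y}w_A(x,y)\Bigr)^2\leq c_A(x)\sum_{y\in Y}c_A(y)\, .
\end{equation}
Our presentation of this step follows \citet[Section~2]{BP}, with capacity in place of total exit time. We give it in Section~\ref{sec:insertion}.

\medskip
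\noindent\textbf{Step 2. Find large couplings by packing.}
Let $U$ be any set of $n/s$ vertices. Grow disjoint cells around its points by following the electrical current. Some cell must stop before its size exceeds $s$, and half of its current then enters other cells. This gives $x\in U$ and a set $Y\subset U$ of at most $\Delta s$ points for which the couplings sum to at least $C^{-1}\lambda_2/s$ (Lemma~\ref{lem:cells}).

\medskip
\noindent\textbf{Step 3. Find small capacities from eigenfunctions.}
We choose $U$ so that each $y\in U$ carries an approximate eigenfunction that equals one at $y$, vanishes on the rest of $U$, and has squared norm at most $Cs$. A logarithmic cutoff moves this function to a small set and shows that $c_A(y)\leq C\theta\lambda_2s$ (Section~\ref{sec:localize}).

Inserting Steps~2 and~3 into \eqref{eq:overview} gives $\lambda_2/s\leq C\theta\lambda_2s^{3/2}$, as required (Section~\ref{sec:count}). Using only the largest coupling would lose a factor $\sqrt s$ and give the exponent $1/5$ in \eqref{eq:absolute}. In Sections~\ref{sec:sharp} and~\ref{sec:closed}, we build the traps and prove Theorems~\ref{thm:sharp} and~\ref{thm:closed}.

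\subsection{Related work}\label{ssec:related-work}

\subsubsection{Eigenvalue multiplicity}
The proofs of \citet{JTYZZ} and \citet{MRS} delete a sparse set of vertices and estimate a trace. We keep their use of a sparse set, but we choose it from the eigenfunctions and use no trace estimate. \citet{FHSZ} extended the first of these results to unimodular random graphs, and \citet{LM} extended it to negatively curved surfaces. The largest exact multiplicities that we know have order $\sqrt{n/\log n}$; they were found for adjacency matrices by \citet{HSZZ}.

Two of our ingredients come from \citet{MRS}. They used electrical flows to find a boundary vertex at which a Perron vector is large, and our cells grow by the same principle. They also used a long path attached to trees to show that this estimate is nearly sharp. Our examples are built from such paths.

\subsubsection{Increasing sets}
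\citet[Lemmas~2.2--2.4]{BP} bounded a sum of exit times along an increasing sequence of sets. They related the square of each term to the increment of one monotone quantity, and then combined Cauchy--Schwarz with a packing bound. Section~\ref{sec:insertion} presents its estimate in the same telescoping form.

\subsubsection{Other tools}
The counting bound in Lemma~\ref{lem:gap}(iii) is standard; see \citet{LOG}. Lemma~\ref{lem:interpolation} is the classical choice of interpolation points by maximal volume. Lemma~\ref{lem:cutoff} uses a discrete form of the logarithmic estimate of \citet{Moser}. The norm bound in Proposition~\ref{prop:band} follows the method of \citet{Haagerup}. The one deep result that we use is the theorem of \citet{BC} on random lifts, stated in Section~\ref{ssec:finite}. It is needed only for Theorem~\ref{thm:sharp}.

\subsection{Notation and conventions}

\begin{itemize}
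\item $\En(f,g)\coloneqq\sum_{\{x,y\}}(f(x)-f(y))(g(x)-g(y))$, summed over edges, and $\En(f)\coloneqq\En(f,f)$.
\item $\langle f,g\rangle\coloneqq\sum_xm(x)f(x)g(x)$ and $\|f\|^2\coloneqq\langle f,f\rangle$. We abbreviate $\lambda_2$ to $\lambda$. Note that $\lambda\leq2\Delta$.
\item A path may repeat vertices. Its \defn{interior} is the list of its vertices with the first and last entries removed.
\item The positive constants $C$ and $c$ depend only on $\Delta$, and their values can differ between occurrences. In Sections~\ref{sec:sharp} and~\ref{sec:closed} they are absolute, and $m=1$.
\end{itemize}

\section{Capacities for increasing sets}\label{sec:insertion}

Fix $\mu\geq0$. Let $H\coloneqq L-\mu m$, with quadratic form $\Hm(f)=\En(f)-\mu\|f\|^2$. Call $A\subset V$ \defn{admissible} if the principal submatrix $H_A$ is positive definite. Subsets of admissible sets are admissible. For $\mu=0$, every proper subset of $V$ is admissible.

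For admissible $A$, write $H_A=D-B$, where $D$ is diagonal with positive entries and $B$ is the adjacency matrix of $A$. Every eigenvalue of the nonnegative matrix $D^{-1/2}BD^{-1/2}$ is less than one. By the Perron--Frobenius theorem, so is its spectral radius. Hence
\begin{equation}\label{eq:series}
H_A^{-1}=\sum_{k\geq0}(D^{-1}B)^kD^{-1}\, .
\end{equation}
For distinct $x,y\notin A$, define the \defn{coupling}
\begin{equation}\label{eq:coupling}
w_A(x,y)\coloneqq\one_{\{x\sim y\}}+\sum_{\substack{a,b\in A\\a\sim x,\ b\sim y}}H_A^{-1}(a,b)
=\sum_\gamma\prod_{v}\frac1{\deg v-\mu m(v)}\, .
\end{equation}
The last sum is over paths $\gamma$ from $x$ to $y$ with interior in $A$, and the product is over the interior of $\gamma$. We write $w_A^0$ for the coupling at $\mu=0$. If $x\notin A$ and $A\cup\{x\}$ is admissible, define the \defn{capacity}
\[
c_A(x)\coloneqq\min\bigl\{\Hm(f):f(x)=1,\ \supp f\subseteq A\cup\{x\}\bigr\}>0\, .
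\]
If $A\subseteq A'$, then, whenever the terms are defined,
\begin{equation}\label{eq:monotone}
0\leq w^0_A(x,y)\leq w_A(x,y)\leq w_{A'}(x,y),
\qquad c_{A'}(x)\leq c_A(x)\, .
\end{equation}

\begin{lemma}[Effect of one new vertex]\label{lem:one}
Let $x,y\notin A$ be distinct, and suppose that $A\cup\{x,y\}$ is admissible. Then
\[
c_A(x)-c_{A\cup\{y\}}(x)=\frac{w_A(x,y)^2}{c_A(y)}\, .
\]
\end{lemma}

\begin{proof}
Minimize $\Hm(f)$ over functions supported in $A\cup\{x,y\}$ with $f(x)=\alpha$ and $f(y)=\beta$. The minimum is the quadratic form of the Schur complement of $H_A$. Its diagonal entries are $c_A(x)$ and $c_A(y)$ by definition, and its off-diagonal entry is $-w_A(x,y)$ by \eqref{eq:coupling}. The minimum is therefore
\[
c_A(x)\alpha^2-2w_A(x,y)\alpha\beta+c_A(y)\beta^2\, .
\]
Setting $\alpha=1$ and minimizing over $\beta$ gives $c_{A\cup\{y\}}(x)$.
\end{proof}

\begin{lemma}[Sum of couplings]\label{lem:insertion}
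Let $A$, $Y$ and $\{x\}$ be disjoint sets whose union is admissible. Then
\[
\Bigl(\sum_{y\in Y}w_A(x,y)\Bigr)^2\leq c_A(x)\sum_{y\in Y}c_A(y)\, .
\]
\end{lemma}

\begin{proof}
List $Y$ as $y_1,\ldots,y_M$, and let $A_i\coloneqq A\cup\{y_1,\ldots,y_i\}$. By \eqref{eq:monotone} and Lemma~\ref{lem:one},
\[
\sum_{i=1}^M\frac{w_A(x,y_i)^2}{c_A(y_i)}
\leq\sum_{i=1}^M\frac{w_{A_{i-1}}(x,y_i)^2}{c_{A_{i-1}}(y_i)}
=c_{A_0}(x)-c_{A_M}(x)\leq c_A(x)\, .
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Currents between cells}\label{sec:cells}

We first record three consequences of the spectral gap.

\begin{lemma}[Bounds from the gap]\label{lem:gap}
Let $f$ be supported in $B\subset V$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\En(f)\geq\lambda(1-\Delta|B|/n)\|f\|^2$.
\item If $|B|\leq n/(2\Delta)$ and $f(x)=1$ for some $x$, then $\En(f)\geq\sqrt\lambda/3$.
\item For every $t\geq\lambda$, we have $N[\lambda,t]\leq2\Delta n\sqrt t$.
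\end{enumerate}
\end{lemma}

\begin{proof}
We have $\En(f)\geq\lambda\bigl(\|f\|^2-\langle f,1\rangle^2/m(V)\bigr)$ and $\langle f,1\rangle^2\leq m(B)\|f\|^2$. This gives (i).

Next let $g$ be any function that is positive at $x$ and nonpositive at some vertex. Join these two vertices by a simple path, and sum the increments of $(g^+)^2$ along it. Cauchy--Schwarz gives
\begin{equation}\label{eq:pointwise}
g(x)^2\leq2\|g\|\,\En(g)^{1/2}\, .
\end{equation}
In the setting of (ii), part~(i) gives $\|f\|^2\leq2\En(f)/\lambda$. Hence $1\leq2\sqrt{2/\lambda}\,\En(f)$, which proves (ii).

For (iii), let $\varphi_i$ be orthonormal eigenfunctions, fix $x$, and put $g=\sum_{\lambda\leq\lambda_i\leq t}\varphi_i(x)\varphi_i$. Then $\langle g,1\rangle=0$, $g(x)=\|g\|^2$, and $\En(g)\leq t\|g\|^2$. By \eqref{eq:pointwise},
\[
\sum_{\lambda\leq\lambda_i\leq t}\varphi_i(x)^2=g(x)\leq2\sqrt t\, .
\]
Multiply by $m(x)$ and sum over $x$.
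\end{proof}

The couplings at $\mu=0$ are electrical currents. Let $x\notin B$, and let $f$ equal one at $x$, be harmonic in $B$, and vanish elsewhere. By \eqref{eq:coupling}, the current entering a vertex $z\notin B\cup\{x\}$ is $\sum_{b\sim z}f(b)=w_B^0(x,z)$. The total current is $\En(f)$. Lemma~\ref{lem:gap}(ii) therefore gives
\begin{equation}\label{eq:current}
\sum_{z\notin B\cup\{x\}}w_B^0(x,z)\geq\frac{\sqrt\lambda}3
\qquad\text{whenever }|B|+1\leq\frac n{2\Delta}\, .
\end{equation}

\begin{lemma}[Packing cells]\label{lem:cells}
Let $U\subseteq V$ be nonempty, and suppose that $s\coloneqq n/|U|\leq n/(2\Delta)$. There are $x\in U$, $Y\subseteq U\setminus\{x\}$ and $A\subseteq V\setminus U$ such that
\[
|Y|\leq\Delta s,\qquad|A|\leq(\Delta s+1)s,\qquad
\sum_{y\in Y}w_A^0(x,y)\geq\frac\lambda{36\Delta^2s}\, .
\]
\end{lemma}

\begin{proof}
Put $F\coloneqq\sqrt\lambda/3$ and $\tau\coloneqq F/(2\Delta s)\leq1$. We grow disjoint sets $B_y\subseteq V\setminus U$, one for each $y\in U$, starting from empty sets. The \defn{cell} of $y$ is $B_y\cup\{y\}$, and a vertex is \defn{free} if it lies in no cell. As long as there are $y\in U$ and a free vertex $z$ with
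\[
|B_y|+1\leq s\qquad\text{and}\qquad w^0_{B_y}(y,z)\geq\tau\, ,
\]
add $z$ to $B_y$. This process stops, and at the end $|B_y|\leq s$ for every $y$.

The cells are disjoint and $n=s|U|$, so the cell of some $x$ has at most $s$ vertices. At most $\Delta s$ vertices outside this cell are adjacent to it. Those that are free receive current less than $\tau$ each, hence at most $F/2$ in total. Let $Y$ be the set of $y\in U\setminus\{x\}$ whose cell is adjacent to the cell of $x$. Then $|Y|\leq\Delta s$, and \eqref{eq:current} gives
\begin{equation}\label{eq:half}
\sum_{y\in Y}\ \sum_{z\in B_y\cup\{y\}}w^0_{B_x}(x,z)\geq\frac F2\, .
\end{equation}

Let $A\coloneqq B_x\cup\bigcup_{y\in Y}B_y$. Fix $y\in Y$ and $z\in B_y$, and let $B'$ be the value of $B_y$ just before $z$ was added. Thus $w^0_{B'}(z,y)\geq\tau$. Follow a path from $x$ to $z$ with interior in $B_x$ by a path from $z$ to $y$ with interior in $B'$. The result is a path from $x$ to $y$ with interior in $A$. Its weight in \eqref{eq:coupling} is the product of the two weights divided by $\deg z$. No path is obtained twice, because $z$ is its first vertex outside the cell of $x$. Hence
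\[
w_A^0(x,y)\geq w^0_{B_x}(x,y)+\frac\tau\Delta\sum_{z\in B_y}w^0_{B_x}(x,z)\, .
\]
Summing over $y$ and using \eqref{eq:half} gives the lower bound $F\tau/(2\Delta)=\lambda/(36\Delta^2s)$.
\end{proof}

\section{Localized eigenfunctions}\label{sec:localize}

Fix $\eta\in[0,1]$. Let $W$ be the span of the eigenfunctions with eigenvalues in $[\lambda,(1+\eta)\lambda]$, and let $N\coloneqq\dim W$.

\begin{lemma}[Interpolation points]\label{lem:interpolation}
There is a set $U\subseteq V$ with $|U|=\lceil N/2\rceil$ such that, for each $x\in U$, some $f_x\in W$ satisfies
\[
f_x(x)=1,\qquad f_x=0\text{ on }U\setminus\{x\},\qquad\|f_x\|^2\leq2\Delta n/N\, .
\]
\end{lemma}

\begin{proof}
For $y\in V$, let $e_y\in W$ satisfy $\langle f,e_y\rangle=f(y)$ for all $f\in W$. These vectors span $W$. Among sets of size $\lceil N/2\rceil$, choose $U$ to maximize the Gram determinant of $(e_y)_{y\in U}$. The maximum is positive.

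Fix $x\in U$, and let $\Pi$ be the orthogonal projection of $W$ onto the subspace of functions that vanish on $U\setminus\{x\}$. This subspace has dimension at least $N/2$. Replacing $x$ by $y$ multiplies the Gram determinant by $\|\Pi e_y\|^2/\|\Pi e_x\|^2$. Therefore
\[
\|\Pi e_x\|^2=\max_y\|\Pi e_y\|^2\geq\frac1{m(V)}\sum_ym(y)\|\Pi e_y\|^2
=\frac{\operatorname{rank}\Pi}{m(V)}\geq\frac N{2\Delta n}\, .
\]
Take $f_x\coloneqq\Pi e_x/\|\Pi e_x\|^2$.
\end{proof}

The functions $f_x$ may be spread over the whole graph. The next lemma localizes them at small cost. The cutoff is built from a Green function, which makes the cost proportional to $\lambda$.

\begin{lemma}[Logarithmic cutoff]\label{lem:cutoff}
Suppose that $\lambda\geq n^{-1/4}$. For each $x\in V$ there is $\chi_x\colon V\to[0,1]$ with $\chi_x(x)=1$ and $|\supp\chi_x|\leq3\Delta^2\sqrt n$ such that every $f\in W$ satisfies
\[
\En(\chi_xf)-\lambda\|\chi_xf\|^2\leq\bigl(\eta+160\log^{-2}n\bigr)\lambda\|f\|^2\, .
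\]
\end{lemma}

\begin{proof}
Let $u$ solve $Lu+\lambda mu=\one_{\{x\}}$. Expanding the inverse as in \eqref{eq:series} shows that $u>0$. Summing the equation over $V$ gives $\sum_vu(v)\leq1/\lambda$. The equation at $x$ gives $u(x)\geq1/(3\Delta^2)$. Define
\[
\chi=\chi_x\coloneqq\min\Bigl\{1,\Bigl(1+\frac{4\log(u/u(x))}{\log n}\Bigr)^{\!+}\Bigr\}\, .
\]
Its support is $\{u>n^{-1/4}u(x)\}$, which has size at most $3\Delta^2n^{1/4}/\lambda\leq3\Delta^2\sqrt n$.

We claim that every function $f$ satisfies
\begin{equation}\label{eq:log}
\sum_{\{a,b\}}|f(a)f(b)|\bigl(\log u(a)-\log u(b)\bigr)^2\leq4\En(f)+2\lambda\|f\|^2\, .
\end{equation}
Since $\En(|f|)\leq\En(f)$, we may assume that $f\geq0$, and by continuity that $f>0$. On an edge $\{a,b\}$, write $u(a)/u(b)=e^{2t}$ and $f(a)/f(b)=e^{2r}$. Direct expansion gives
\begin{align*}
(f(a)-f(b))^2&=4f(a)f(b)\sinh^2r\, ,\\
(u(a)-u(b))\Bigl(\frac{f(a)^2}{u(a)}-\frac{f(b)^2}{u(b)}\Bigr)&=4f(a)f(b)\bigl(\sinh^2r-\sinh^2(r-t)\bigr)\, .
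\end{align*}
The sum of the second line over all edges is $\sum_vLu(v)f(v)^2/u(v)\geq-\lambda\|f\|^2$. Hence
\[
\sum_{\{a,b\}}4f(a)f(b)\sinh^2(r-t)\leq\En(f)+\lambda\|f\|^2\, .
\]
Now \eqref{eq:log} follows from $t^2\leq2\sinh^2r+2\sinh^2(r-t)$.

Finally, let $f\in W$. Expanding on each edge gives
\[
\En(\chi f)-\lambda\|\chi f\|^2
=\bigl\langle\chi^2f,(m^{-1}L-\lambda)f\bigr\rangle+\sum_{\{a,b\}}f(a)f(b)\bigl(\chi(a)-\chi(b)\bigr)^2\, .
\]
The first term is at most $\eta\lambda\|f\|^2$. By \eqref{eq:log} and $\En(f)\leq2\lambda\|f\|^2$, the second is at most $(4/\log n)^2\cdot10\lambda\|f\|^2$.
\end{proof}

\section{The eigenvalue count}\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By increasing $C$, we may assume that $n$ is large in terms of $\Delta$. Let $W$ and $N$ be as in Section~\ref{sec:localize}, and put $\theta\coloneqq\eta+\log^{-2}n$. If $\lambda<n^{-1/4}$, then Lemma~\ref{lem:gap}(iii) gives $N\leq Cn^{7/8}$, which implies \eqref{eq:relative}. So assume that $\lambda\geq n^{-1/4}$.

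Take $U$ from Lemma~\ref{lem:interpolation} and let $s\coloneqq n/|U|$, so that $n/s\leq N\leq2n/s$. If $s>\log n$, then \eqref{eq:relative} again holds. So assume that $s\leq\log n$, and take $x$, $Y$ and $A$ from Lemma~\ref{lem:cells}. For $y\in Y\cup\{x\}$ let $g_y\coloneqq\chi_yf_y$, and put
\[
A'\coloneqq A\cup\bigcup_{y\in Y\cup\{x\}}\bigl(\supp g_y\setminus\{y\}\bigr)\, .
\]
The set $A'$ is disjoint from $U$, and $A'\cup Y\cup\{x\}$ has at most $C\sqrt n\log n$ vertices. By Lemma~\ref{lem:gap}(i), this union is admissible for
\[
\mu\coloneqq(1-\log^{-2}n)\lambda\, .
\]
Each $g_y$ equals one at $y$ and is supported in $A'\cup\{y\}$. Lemmas~\ref{lem:cutoff} and~\ref{lem:interpolation} give
\[
c_{A'}(y)\leq\Hm(g_y)\leq\bigl(\eta+161\log^{-2}n\bigr)\lambda\|f_y\|^2\leq C\theta\lambda s
\qquad(y\in Y\cup\{x\})\, .
\]
Combining Lemma~\ref{lem:cells}, \eqref{eq:monotone} and Lemma~\ref{lem:insertion}, we obtain
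\[
\frac\lambda{36\Delta^2s}\leq\sum_{y\in Y}w_{A'}(x,y)\leq\sqrt{\Delta s}\cdot C\theta\lambda s\, .
\]
Thus $1/s\leq C\theta^{2/5}$, which proves \eqref{eq:relative}. Taking $\eta=0$ bounds the multiplicity.

For \eqref{eq:absolute}, suppose first that $\lambda\leq\delta^{4/9}$. Then $\lambda+\delta\leq2\delta^{4/9}$, and Lemma~\ref{lem:gap}(iii) gives the bound. Otherwise $\delta/\lambda\leq\delta^{5/9}$, and we apply \eqref{eq:relative} with $\eta=\delta^{5/9}$.
\end{proof}

\section{Optimality of the exponents}\label{sec:sharp}

We attach paths to a tree and show that their lowest modes form a narrow band. We then pass to finite regular graphs. Throughout, $\ell$ is a sufficiently large integer.

\subsection{A tree with paths attached}\label{ssec:tree}

Let $\T$ be the infinite $3$-regular tree. For small $E\geq0$, its Green function is
\[
(L-E)^{-1}(x,y)=a(E)\zeta^{\dist(x,y)},
\qquad\zeta^{-1}+2\zeta=3-E,\qquad a(E)=\frac1{3-E-3\zeta}\, ,
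\]
where $\zeta=\frac12+O(E)$. The function $a$ is increasing, and $\frac23\leq a(E)\leq1$. For a nonempty set $U\subset\T$, let $K_E$ be the restriction of this kernel to $U\times U$. It is a bounded positive operator on $\ell^2(U)$ with a bounded inverse.

Form $\T_U$ by attaching a path of $\ell$ new vertices to each $u\in U$. Label $u$ by $0$ and the new vertices by $1,\ldots,\ell$. Write $E=2-2\cos\omega$. Up to a constant factor, the only solution of $Lf=Ef$ at the vertices $1,\ldots,\ell$ is
\[
f_\omega(t)\coloneqq\cos\bigl(\omega(\ell+\tfrac12-t)\bigr)\qquad(0\leq t\leq\ell)\, .
\]
For $0<\omega<\pi/\ell$, define
\[
r(E)\coloneqq\frac{f_\omega(0)}{f_\omega(1)-f_\omega(0)}=\frac{\cot(\omega\ell)\cot(\omega/2)-1}2\, .
\]
Let $E_0<E_*<E_1$ be the values of $E$ at $\omega=\pi/(4\ell)$, $\pi/(2\ell+1)$ and $\pi/\ell$. These three numbers and $E_1-E_*$ all have order $\ell^{-2}$. The number $E_*$ is the lowest eigenvalue of the path with zero boundary condition at $0$. The formula for $r$ gives
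\begin{equation}\label{eq:r}
\begin{gathered}
r>2\ \text{ on }(0,E_0],\qquad r\leq0\ \text{ on }[E_*,E_1),\\
r'(E)\leq-\frac\ell{2E}\leq-\frac{\ell^3}5\ \text{ on }(0,E_*]\, .
\end{gathered}
\end{equation}

\begin{lemma}[Low spectrum]\label{lem:low}
Zero is not in the spectrum of the Laplacian of $\T_U$. A number $E\in(0,E_1)$ is in this spectrum if and only if $r(E)$ is in the spectrum of $K_E$.
\end{lemma}

\begin{proof}
Take the Schur complement of $L-E$ that removes the vertices of $\T\setminus U$. This replaces the operator $L-E$ of the tree by $K_E^{-1}$, acting at the vertices labeled $0$. By the spectral theorem for $K_E$, the result fails to be invertible exactly when, for some $\sigma$ in the spectrum of $K_E$, there is a nonzero function $f$ on $\{0,\ldots,\ell\}$ with
\[
Lf=Ef\ \text{ on }\{1,\ldots,\ell\},\qquad f(0)/\sigma+f(0)-f(1)=0\, .
\]
The first condition makes $f$ a multiple of $f_\omega$. The second then fails if $E=0$, and says that $\sigma=r(E)$ if $E>0$.
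\end{proof}

\begin{proposition}[A narrow band]\label{prop:band}
Let $\ell=2^j$, and suppose that distinct points of $U$ are at distance more than $2j$. There is an interval $I\subset[E_0,E_*]$ of length at most $C\ell^{-9/2}$ that contains all the spectrum of $\T_U$ below $E_1$.
\end{proposition}

\begin{proof}
We first bound $K_E-a(E)$ for $E<E_1$. Fix an end of $\T$, so that every vertex has one parent and two children. Let $Q_i\colon\ell^2(U)\to\ell^2(\T)$ send $\one_{\{u\}}$ to the indicator of the $i$th ancestor of $u$. Then $\|Q_i\|^2$ is the largest number of points of $U$ with the same $i$th ancestor. Distinct points of $U$ have distinct $j$th ancestors, so $\|Q_i\|^2\leq2^{(i-j)^+}$.

If $x,y\in U$ are distinct, then the $i$th ancestor of $x$ equals the $i'$th ancestor of $y$ for some $i,i'\geq0$ with $i+i'=\dist(x,y)>2j$. Hence, entry by entry,
\[
0\leq K_E-a(E)\leq\sum_{i+i'>2j}\zeta^{i+i'}Q_i^*Q_{i'}\, .
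\]
Fix $t>2j$ and consider the sum of $\|Q_i\|\|Q_{i'}\|$ over $i+i'=t$. The terms with $\min\{i,i'\}\leq j$ contribute at most $C2^{(t-j)/2}$. The others contribute at most $(t-2j)2^{t/2-j}$. Since $\sqrt2\zeta\leq\frac34$ and $(2\zeta)^{2j}\leq C$, we get
\[
\|K_E-a(E)\|\leq C2^{-j/2}\sum_{t>2j}(t-2j)(\sqrt2\zeta)^t\leq C\ell^{-3/2}\, .
\]

By Lemma~\ref{lem:low}, the spectrum below $E_1$ lies in
\[
I\coloneqq\bigl\{E\in(0,E_1):|r(E)-a(E)|\leq C\ell^{-3/2}\bigr\}\, .
\]
By \eqref{eq:r} and the monotonicity of $a$, this is an interval in $[E_0,E_*]$ of length at most $C\ell^{-9/2}$.
\end{proof}

\subsection{Finite regular graphs}\label{ssec:finite}

We use the following theorem of \citet{BC}. Let $b_0=b_0^*,b_1,\ldots,b_q$ be fixed $p\times p$ matrices, and let $S_1,\ldots,S_q$ be independent uniform $M\times M$ permutation matrices. Consider the restriction of
\[
b_0\otimes\mathrm{Id}+\sum_{i=1}^q\bigl(b_i\otimes S_i+b_i^*\otimes S_i^*\bigr)
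\]
to $\mathbb C^p\otimes\one^\perp$. As $M\to\infty$, its spectrum converges in probability, in Hausdorff distance, to the spectrum of the operator in which the $S_i$ are replaced by the generators of the free group in its regular representation.

We also need a way to make a graph regular. Let $X$ be a simple graph with degrees in $\{1,2,3,4\}$, and let $h_1,h_2,h_3$ be the nonzero elements of $\mathbb F_2^2$. Form $\widetilde X$ from four copies of $X$, indexed by $h\in\mathbb F_2^2$, by joining $(v,h)$ to $(v,h+h_i)$ for $1\leq i\leq4-\deg v$. This graph is simple and $4$-regular. Decomposing by the characters $\xi$ of $\mathbb F_2^2$ gives
\begin{equation}\label{eq:regular}
L_{\widetilde X}\cong\bigoplus_\xi(L_X+V_\xi),
\qquad V_\xi(v)\coloneqq\sum_{i\leq4-\deg v}\bigl(1-\xi(h_i)\bigr)\geq0\, .
\end{equation}
For trivial $\xi$ we have $V_\xi=0$. For the other characters, $V_\xi\geq2$ at every vertex of degree at most two.

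\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\ell=2^j$. Take the ball of radius $j$ around a vertex $o$ of $\T$, which has $3\ell-2$ vertices. Join its leaves in a cycle, and attach a path of $\ell$ new vertices at $o$. Call this graph $X_0$. Its universal cover is $\T_U$, where $U$ is the preimage of $o$. Distinct points of $U$ are at distance more than $2j$. Let $I$ be the interval from Proposition~\ref{prop:band}, and let $J$ be its closed $\ell^{-9/2}$-neighborhood.

Let $X$ be the $M$-fold cover of $X_0$ given by independent uniform permutations on the edges of the cycle and the identity on the other edges. Its eigenvalues are those of $X_0$ together with \emph{new} eigenvalues, whose eigenfunctions sum to zero on each fiber. The edges outside the cycle form a spanning tree of $X_0$, so the limiting operator in the theorem of Bordenave and Collins is the Laplacian of $\T_U$. For every large $M$, we can therefore fix $X$ so that all new eigenvalues in $[0,E_*]$ lie in $J$.

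If $f(o)=0$, then $f(v)^2\leq j\En(f)$ at every vertex $v$ of the ball. So on the ball, the lowest eigenvalue with zero boundary condition at $o$ is at least $1/(3\ell j)>E_*$. On the path it is $E_*$. By interlacing, the second eigenvalue of $X_0$ is at least $E_*$. It follows that zero is a simple eigenvalue of $X$, and that all other eigenvalues are at least $\min J$.

The $M$ attached paths of $X$ are disjoint and nonadjacent, and each supports a function with Rayleigh quotient $E_*$. Hence $X$ has at least $M$ eigenvalues in $[0,E_*]$. At most $4\ell$ of these come from $X_0$, so at least $M-4\ell$ lie in $J$.

Now pass to $\widetilde X$. Each vertex $v$ of a copy of the ball is within $j+1$ steps of the first vertex $v'$ of the attached path. By Cauchy--Schwarz, $f(v)^2$ is at most $j+2$ times the sum of $f(v')^2$ and the energy of $f$ along these steps. For nontrivial $\xi$ we have $V_\xi\geq2$ on the attached paths. Summing over $v$ shows that all eigenvalues of $L_X+V_\xi$ are at least $1/(4\ell(j+2))>\max J$.

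By \eqref{eq:regular}, the graph $\widetilde X$ is connected, and its spectral gap lies in $J$. It has $n\leq16\ell M$ vertices. For $M\geq8\ell$, we conclude that
\[
\lambda_2\geq c\ell^{-2},\qquad N[\lambda_2,\lambda_2+C\ell^{-9/2}]\geq\frac n{32\ell}\, .
\]
Choose $\ell$ to be a power of two comparable to a large constant times $\eta^{-2/5}$ for the first claim, and to a large constant times $\delta^{-2/9}$ for the second. Taking $m=\deg$ only divides all eigenvalues by four.
\end{proof}

\section{Closed walks}\label{sec:closed}

A single attached path confines a closed walk. In $2k$ steps, the walk visits the $\ell$ vertices of the path and about $\ell$ nearby vertices of the tree, and it spends time of order at most $k\ell^{-4}$ elsewhere. These terms balance at $\ell=k^{1/5}$.

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
By increasing $C$, we may assume that $k$ is large. Let $\ell\coloneqq\lceil k^{1/5}\rceil$, and choose $j$ with $2^j\leq\ell<2^{j+1}$. We first work on $\T_{\{o\}}$ with the symmetric transition matrix $P\coloneqq\mathrm{Id}-L/4$. Let $x$ be the far end of the attached path, and let $D$ be the set of tree vertices at distance more than $j$ from $o$. At most $4\ell$ vertices lie outside $D$.

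Here $K_E$ is the number $a(E)$. By Lemma~\ref{lem:low} and \eqref{eq:r}, the spectrum of $L$ below $E_1$ is a single point $E\in(E_0,E_*)$, the solution of $r(E)=a(E)$. It is a simple eigenvalue. Its eigenfunction is positive, and equals $f_\omega$ on the path and $f_\omega(0)\zeta^{\dist(o,\cdot)}$ on the tree. We have
\[
f_\omega(0)=a(E)\bigl(f_\omega(1)-f_\omega(0)\bigr)\leq\omega\leq C/\ell\, ,
\]
while $f_\omega(x)\geq\frac12$ and $\sum_tf_\omega(t)^2$ has order $\ell$. Since $\zeta=\frac12+O(\ell^{-2})$, the normalized eigenfunction $\psi$ satisfies
\begin{equation}\label{eq:psi}
\psi(x)^2\geq c/\ell,\qquad
\|\one_D\psi\|^2\leq C\ell^{-3}\sum_{d>j}(2\zeta^2)^d\leq C\ell^{-4}\, .
\end{equation}

Put $\rho\coloneqq1-E/4$, so that $P\psi=\rho\psi$ and $P^{2k}(x,x)\geq\rho^{2k}\psi(x)^2$. The degrees of adjacent vertices sum to at most seven, so $\|L\|\leq7$. The rest of the spectrum of $P$ therefore lies in $[-\frac34,1-E_1/4]$, and
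\[
\|P^t(\cdot,x)-\rho^t\psi(x)\psi\|\leq\rho^te^{-ct/\ell^2}\, .
\]
Also $P^t(y,x)\psi(x)\leq(P^t\psi)(y)=\rho^t\psi(y)$ for all $y$ and $t$. Let $t_0\coloneqq C\ell^2\log\ell$ with $C$ large. These two estimates and \eqref{eq:psi} give
\[
\|\one_DP^t(\cdot,x)\|\leq C\rho^t\psi(x)\cdot
\begin{cases}
\ell^{-2},&t\geq t_0,\\
\ell^{-1},&t<t_0.
\end{cases}
\]
Start the chain at $x$ and condition it to be at $x$ at time $2k$. By Cauchy--Schwarz, the probability that it is in $D$ at time $t$ is at most
\[
\frac{\|\one_DP^t(\cdot,x)\|\,\|\one_DP^{2k-t}(\cdot,x)\|}{P^{2k}(x,x)}\, .
\]
This is at most $C\ell^{-4}$ for $t_0\leq t\leq2k-t_0$, and at most $C\ell^{-2}$ for the other $t$. The expected number of distinct vertices visited is thus at most
\begin{equation}\label{eq:support}
4\ell+Ck\ell^{-4}+Ct_0\ell^{-2}\leq C\ell\, .
\end{equation}

Finally, replace $\T$ by a finite connected $3$-regular graph of girth greater than $2k+1$, and call the resulting graph $X$. A closed walk of length $2k$ from $x$ stays within distance $k$ of $x$, so \eqref{eq:support} holds on $X$. The graph $\widetilde X$ is connected and $4$-regular, and it has more than $2k$ vertices. Simple random walk on $\widetilde X$ projects to the chain $P$ on $X$.

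In the decomposition \eqref{eq:regular}, each character makes a nonnegative contribution to the return probability at time $2k$. So the return probability at $(x,0)$ is at least $\frac14P^{2k}(x,x)$. The projection of a uniform closed walk from $(x,0)$ therefore has density at most four with respect to the conditioned chain above. Each vertex of $X$ has four preimages, so the expected support is at most $16$ times the bound in \eqref{eq:support}.
\end{proof}

\section{Open questions}\label{sec:questions}

\begin{problem}[Exact multiplicity]\label{prob:exact}
Is the multiplicity of $\lambda_2$ at most $Cn^{1-c}$ on connected graphs of bounded degree?
\end{problem}

The examples of Section~\ref{sec:sharp} have many eigenvalues close to $\lambda_2$, but we do not know whether many of them can be equal.

\begin{problem}[A fixed gap]\label{prob:gap}
Suppose that $\lambda_2$ is bounded below by a positive constant. Does \eqref{eq:relative} hold with $2/3$ in place of $2/5$?
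\end{problem}

The heuristic of Section~\ref{ssec:proof-overview} gives $2/3$ when the traps have bounded size.

\begin{problem}[Surfaces]\label{prob:surfaces}
On closed hyperbolic surfaces of genus $g$ with injectivity radius bounded below, does the first positive eigenvalue have multiplicity at most $g/\log^{4/5-o(1)}g$?
\end{problem}

The bound of \citet{LM} is $O(g/\log\log g)$.

\begin{thebibliography}{10}

\bibitem[Bordenave and Collins(2019)]{BC}
C.~Bordenave and B.~Collins.
\newblock Eigenvalues of random lifts and polynomials of random permutation matrices.
\newblock \emph{Ann. of Math. (2)}, 190:811--875, 2019.

\bibitem[Bou-Rabee and Peres(2026)]{BP}
A.~Bou-Rabee and Y.~Peres.
\newblock Once-reinforced random walk on $\mathbb Z^d$ has range exponent at least $d/(d+1)$.
\newblock arXiv:2610.00090, 2026.

\bibitem[Fr\k{a}czyk et~al.(2024)Fr\k{a}czyk, Hayes, Sudan, and Zhao]{FHSZ}
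M.~Fr\k{a}czyk, B.~Hayes, M.~Sudan, and Y.~Zhao.
\newblock Spectral non-concentration near the top for unimodular random graphs.
\newblock Preprint, 2024.

\bibitem[Haagerup(1979)]{Haagerup}
U.~Haagerup.
\newblock An example of a non nuclear $C^*$-algebra, which has the metric approximation property.
\newblock \emph{Invent. Math.}, 50:279--293, 1979.

\bibitem[Haiman et~al.(2022)Haiman, Schildkraut, Zhang, and Zhao]{HSZZ}
M.~Haiman, C.~Schildkraut, S.~Zhang, and Y.~Zhao.
\newblock Graphs with high second eigenvalue multiplicity.
\newblock \emph{Bull. Lond. Math. Soc.}, 54:1630--1652, 2022.

\bibitem[Jiang et~al.(2021)Jiang, Tidor, Yao, Zhang, and Zhao]{JTYZZ}
Z.~Jiang, J.~Tidor, Y.~Yao, S.~Zhang, and Y.~Zhao.
\newblock Equiangular lines with a fixed angle.
\newblock \emph{Ann. of Math. (2)}, 194:729--743, 2021.

\bibitem[Letrouit and Machado(2024)]{LM}
C.~Letrouit and S.~Machado.
\newblock Maximal multiplicity of Laplacian eigenvalues in negatively curved surfaces.
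\newblock \emph{Geom. Funct. Anal.}, 34, 2024.

\bibitem[Lyons and Oveis~Gharan(2018)]{LOG}
R.~Lyons and S.~Oveis~Gharan.
\newblock Sharp bounds on random walk eigenvalues via spectral embedding.
\newblock \emph{Int. Math. Res. Not. IMRN}, 2018(24):7555--7605, 2018.

\bibitem[McKenzie et~al.(2021)McKenzie, Rasmussen, and Srivastava]{MRS}
T.~McKenzie, P.~M.~R. Rasmussen, and N.~Srivastava.
\newblock Support of closed walks and second eigenvalue multiplicity of graphs.
\newblock In \emph{Proceedings of the 53rd Annual ACM Symposium on Theory of Computing}, pages 396--407, 2021.

\bibitem[Moser(1961)]{Moser}
J.~Moser.
\newblock On Harnack's theorem for elliptic differential equations.
\newblock \emph{Comm. Pure Appl. Math.}, 14:577--591, 1961.

\end{thebibliography}

\end{document}
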